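\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\wid}{wd}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\til}{\tilde}
\newcommand{\bd}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}

\title{One-dimensional models for circloids with nontrivial rotation}
\author{Claude}
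\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A circloid is a continuum that separates the annulus into two components and is minimal with this property. We describe the dynamics of an annulus homeomorphism on any invariant circloid that carries more than one rotation number, assuming no attraction, dissipation or smoothness. In exactly one direction of time, every long continuum in the lift of the circloid is stretched over the whole rotation interval. After collapsing the continua that are never stretched, the dynamics becomes the natural extension of a mixing map of a circle with dendrites attached, and it is conjugate to an attractor of an annulus homeomorphism. For a $C^{1+\epsilon}$ diffeomorphism, the boundary of the circloid is the closure of a stable or unstable branch of a periodic saddle.
\end{abstract}

\maketitle

Poincar\'e's theory attaches to a circle homeomorphism a number and a model: the rotation number and, when it is irrational, the rigid rotation onto which the dynamics projects monotonically. For a homeomorphism $f$ of the annulus $\A=\T^1\times\R$ isotopic to the identity, invariant circles have to be replaced by more general continua. A continuum $K\subset\A$ is an \emph{essential annular continuum} if its complement has exactly two components, one at each end. It is a \emph{circloid} if it is minimal with this property, and a \emph{cofrontier} if moreover its interior is empty. A circloid may be as wild as the pseudo-circle, and the points of an invariant one need not share a rotation number.

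Let $\pi\colon\R^2\to\A$ be the universal covering, $F$ a lift of $f$, $K$ an invariant circloid and $\cK=\pi^{-1}(K)$. The \emph{rotation set} $\rho(F,K)$ consists of the limits $\lim_n\pr_1(F^n(z)-z)/n$, $z\in\cK$. Extending work of Handel \cite{Han90} and of Barge and Gillette \cite{BG91}, Koropecki \cite{Kor17} proved that it is a closed interval whose elements are all realized by ergodic measures. When $\bd K$ is decomposable, the interval is a point and Poincar\'e's theory survives \cite{JK17}. This paper concerns the opposite case, in which the interval is nondegenerate.

The familiar examples of this case are of two kinds. There are attractors, such as those of Birkhoff \cite{LC88} and the inverse limits of circle endomorphisms \cite{BO15}. There are also their time reversals, which appear as boundaries between two basins. For these examples Passeggi, Potrie and Sambarino \cite{PPS18} proved that the entropy is positive; see also \cite{LT22,PT}. Nothing in the definition of a circloid suggests attraction or repulsion, however. Our main result says that, up to a monotone factor, no other kind of example exists, and it provides a model for the dynamics.

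The \emph{width} $\wid(C)$ of a set $C\subset\R^2$ is the diameter of $\pr_1(C)$. The \emph{natural extension} of a map $\varphi\colon X\to X$ is the homeomorphism $(x_0,x_1,\dots)\mapsto(\varphi(x_0),x_0,x_1,\dots)$ of the space $\varprojlim(X,\varphi)$ of backward orbits.

\begin{theoremain}\label{th:model}
Let $f\colon\A\to\A$ be a homeomorphism isotopic to the identity, and $K$ an invariant circloid with nondegenerate rotation interval. After replacing $f$ by $f^{-1}$ if necessary, there are a locally connected continuum $X$ containing exactly one simple closed curve, a continuous surjection $\varphi\colon X\to X$, and a semiconjugacy $H$ from $f|_K$ onto the natural extension of $\varphi$, with the following properties.
\begin{itemize}
\item[(1)] The fibers of $H$ are the projections of the maximal continua $C\subset\cK$ such that $\sup_{n\in\Z}\wid(F^n(C))<\infty$. This supremum is bounded independently of the fiber, and every fiber meets $\bd K$.
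\item[(2)] For every nondegenerate continuum $J\subset X$, the images $\varphi^n(J)$ converge to $X$ in the Hausdorff metric. In particular $\varphi$ is topologically mixing. Its periodic points are dense, and every periodic orbit of the natural extension is the image of a periodic orbit of $f$ with the same period.
\item[(3)] The natural extension is conjugate to the restriction of an annulus homeomorphism to an attracting cofrontier.
\end{itemize}
\end{theoremain}

The space $X$ is a circle with dendrites attached. By (1), the factor is canonical and retains all rotation numbers. The dendrites cannot be omitted: there are circloids with rotation interval containing $[0,1]$ and arbitrarily small entropy \cite{PPS18}, which is impossible for a circle map of degree one. The theorem does not describe the dynamics inside the fibers, and it says nothing about circloids with a single rotation number.

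The direction of time in Theorem \ref{th:model} is determined by the following dichotomy.

\begin{theoremain}\label{th:dichotomy}
Under the hypotheses of Theorem \ref{th:model}, exactly one of $f$ and $f^{-1}$ has the following property, which we state for $f$. There is $M>0$ such that:
\begin{itemize}
\item[(1)] if $C\subset\cK$ is a continuum with $\wid(C)\geq M$, then $\frac1n\pr_1(F^n(C))$ converges to $\rho(F,K)$ in the Hausdorff metric as $n\to+\infty$;
\item[(2)] every continuum $C\subset\cK$ satisfies $\wid(F^{-n}(C))<M$ for all large $n$.
\end{itemize}
\end{theoremain}

For instance, periodic points with different rotation numbers never lie in a common proper subcontinuum of $\bd K$. Another by-product concerns entropy. It is asked in \cite{Kor17} whether a nondegenerate rotation interval forces positive entropy on $K$. The existence of horseshoes in this situation is recorded as a folklore conjecture in \cite{PT}, an earlier version of which announced a proof.

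\begin{corollarymain}\label{cor:entropy}
Every interior point of $\rho(F,K)$ is the rotation number of an ergodic measure of positive entropy supported in $\bd K$.
\end{corollarymain}

For diffeomorphisms the circloid can be identified completely.

\begin{theoremain}\label{th:smooth}
Under the hypotheses of Theorem \ref{th:model}, suppose that $f$ is a $C^{1+\epsilon}$ diffeomorphism. Then $\bd K$ is the closure of a branch of the stable or of the unstable manifold of a hyperbolic periodic point.
\end{theoremain}

In particular $K$ contains an arc. So the pseudo-circle, which can carry a nondegenerate rotation interval for a homeomorphism \cite{BO15}, cannot do so for such a diffeomorphism.

Inverse limit models go back to Williams \cite{Wil67}, who treated hyperbolic attractors. Quotients along stable sets yield tree models for dissipative diffeomorphisms in the work of Crovisier and Pujals \cite{CP18} and of Boro\'nski and \v Stimac \cite{BS23}. Continua with bounded orbits in the universal cover are collapsed by Garc\'ia-Sassi and Tal \cite{GT24} for torus homeomorphisms (see also \cite{GT26}), and the expansion in Theorem \ref{th:model}(2) is of the kind studied by Kato \cite{Kat93}. We use these ideas. The comparison of small disks at periodic points with the prime ends rotation numbers is inspired by \cite{KLN15,PT}.

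The main difficulty is that the expansion has to be derived from the topology of $K$ alone. In Section \ref{sec:sides} we use Le Calvez's transverse foliations to show that the two sides of $K$ are both attracted to it, or both repelled from it, in a weak sense. Section \ref{sec:stretch} turns this into Theorem \ref{th:dichotomy}. Section \ref{sec:model} constructs the model, and Section \ref{sec:smooth} treats diffeomorphisms.

\section{General definitions and topological properties}\label{sec:top}

Let $T(x,y)=(x+1,y)$. Fix a circloid $K$, let $U_\pm$ be the component of $\A\sm K$ at the end $\pm\infty$, and put $\cU_\pm=\pi^{-1}(U_\pm)$. Recall that $K$ is a decreasing intersection of closed annuli, that $\bd K$ is a continuum, and that $\bd K=\bd U_+=\bd U_-$; see \cite[Section 1]{Kor17}. A continuum in $\R^2$ whose first projection contains $[s,t]$ has a subcontinuum whose first projection is exactly $[s,t]$. The set $\bd\cK$ contains such continua for every $[s,t]$, because it separates $\cU_+$ from $\cU_-$.

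A \emph{disk at} $x\in\bd K$ is a closed topological disk $D\subset\A$ with $x$ in its interior. For a compact set $B\subset\A$, let $V_\pm(B)$ be the component of $U_\pm\sm B$ that is a neighborhood of $\pm\infty$. A closed subset of $\A$ contained in $U_\pm$ lies in $V_\pm(D)$ for all sufficiently small disks $D$ at $x$.

Given a disk $D$ at $x$, join each end to $D$ by a simple ray in $U_\pm$, vertical near the end and stopped at its first point in $D$. Join the two endpoints by an arc in $D$ through $x$. We call the resulting line $Y$ a \emph{vertical line through $D$}. The set $Y\sm D$ lies in $V_+(D)\cup V_-(D)$, and its closure misses $K$. The lifts $T^j\til Y$ are pairwise disjoint, have bounded first coordinate, and are ordered from left to right. A continuum that crosses $T^j\til Y$ close to $\cK$ must do so in the corresponding lift of $D$. This gives the following form of \cite[Lemma 1.1]{Kor17}.

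\begin{lemma}\label{lem:dense}
Let $\til D$ be a lift of a disk at a point of $\bd K$. There are $c>0$ and a neighborhood $N$ of $K$ such that a continuum $C\subset\pi^{-1}(N)$ meets $T^j\til D$ whenever $[j-c,j+c]\subset\pr_1(C)$.
\end{lemma}

Adding the circle of prime ends at $K$ turns $U_\pm$ into a half-open annulus (see \cite{KLN15}). We identify it with $\T^1\times[0,\infty)$, preserving the first coordinate near the end. Thus $\cU_\pm$ becomes an open half-plane, whose first coordinate we denote by $u_\pm$. A path in $\cU_\pm$ that lands at a point of $\cK$ also lands at a point of the boundary line. The function $\delta_\pm=u_\pm-\pr_1$ is $T$-invariant, and we regard it as a function on $U_\pm$. We state the next two lemmas for the upper side; they hold equally for the lower one.

\begin{lemma}\label{lem:discrepancy}
Let $D$ be a disk at a point of $\bd K$. Then $\delta_+$ is bounded on $V_+(D)$, and $u_+$ has uniformly bounded oscillation on the lifts of paths in $U_+\sm V_+(D)$.
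\end{lemma}

\begin{proof}
Let $a$ be the upper ray of a vertical line $Y$ through $D$. Prolong it by an arc in $D$, stopped at its first point in $K$. We obtain a simple ray $a'$ from the end to a prime end, whose lifts cut $\cU_+$ into strips on which $u_+$ has bounded oscillation. A path in $V_+(D)$ meets $Y$ and $a'$ at the same points, namely those of $a$. Joining a point of $\pi^{-1}(V_+(D))$ to the region near the end by a lift of such a path, we see that it has the same position among the lifts of $a'$ as among the lifts of $Y$. Hence $\delta_+$ is bounded on $V_+(D)$.

For the second assertion it suffices to show that a lift of a path in $U_+\sm V_+(D)$ meets at most one lift of $a'$. It can meet these lifts only in their prolonged parts. If it met two of them, $U_+\sm V_+(D)$ would contain an essential loop. This loop would separate $V_+(D)$ from $K$, so $\bd V_+(D)\subset D$. That is absurd, since $\A\sm D$ is connected.
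\end{proof}

Let $B$ be a path-connected compact set contained in an open disk of $\A$, let $\til B$ be one of its lifts, and put $\til V=\pi^{-1}(V_+(B))$. An \emph{access to $\til B$} is a path $r\colon[0,1]\to\til V\cup\til B$ with $r(0)\in\til V$, $r([0,1))\subset\cU_+$ and $r(1)\in\cK$. We write $u_+(r)=\lim_{t\to1}u_+(r(t))$.

\begin{lemma}\label{lem:access}
Any two accesses $r,r'$ to $\til B$ satisfy $|u_+(r)-u_+(r')|\leq1$.
\end{lemma}

\begin{proof}
Joining $r(0)$ to $r'(0)$ in $\til V$ gives a path $\gamma$ from $r(1)$ to $r'(1)$. Close it to a loop $c$ by a path in $\til B$. The sets $\til V$, $\til B$ and $T\til B$ are pairwise disjoint, so $c\cap Tc$ is a compact subset of $\til V$ and equals $\gamma\cap T\gamma$. Two loops in the plane have algebraic intersection number zero, hence so do $\gamma$ and $T\gamma$. But if $|u_+(r)-u_+(r')|>1$, their endpoints on the line of prime ends are linked, and this number is $\pm1$.
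\end{proof}

\section{Dynamical definitions and previous results}

From now on $f$, $F$ and $K$ satisfy the hypotheses of Theorem \ref{th:model}.

\subsection{Rotation intervals}
The interval $\rho(F,K)$ is also the set of integrals of the displacement $\pr_1(F(z)-z)$ with respect to invariant probabilities on $K$. For large $n$, the quotients $\pr_1(F^n(z)-z)/n$ are close to it, uniformly in $z\in\cK$. We need the following refinement of \cite[Theorem B]{Kor17}, due to Koropecki and Passeggi.

\begin{theorem}[{\cite[Theorem G]{KP19}}]\label{th:KP}
If $\rho(F,K)$ is nondegenerate, then for every rational $p/q$ in it there is $z\in\bd\cK$ with $F^q(z)=T^p(z)$.
\end{theorem}

\subsection{Prime ends rotation numbers}
The map $F|_{\cU_\pm}$ extends to the closed half-plane. Its translation number on the boundary line is denoted by $\rho_\pm(F)$, and it satisfies $\rho_\pm(T^{-p}F^q)=q\rho_\pm(F)-p$.

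\begin{proposition}[{\cite[Lemma 5.1]{FL03}, \cite[Proposition 3.2]{Kor17}}]\label{pro:extension}
If $\rho_+(F)$ and $\rho_-(F)$ are nonzero, there is a homeomorphism $f'$ of $\A$ with a lift that agrees with $F$ near $\cK$ and has no fixed point outside $\cK$.
\end{proposition}

The cited statement is for the closed annulus. Extending the map outside a closed annulus so that it preserves horizontal circles, we may require that all orbits of $f'$ be relatively compact. By Alexander's trick, $f'$ is isotopic to $f$ relative to $K$.

\subsection{Transverse foliations}
We use two facts of Brouwer theory (see \cite{Fra88}). For an orientation-preserving homeomorphism of the plane without fixed points, every orbit tends to infinity, and an open disk disjoint from its image is disjoint from all its iterates.

An identity isotopy $I$ of $f$ is \emph{maximal} if no fixed point of $f$ outside $\fix(I)$ has a contractible trajectory in $\A\sm\fix(I)$. Every identity isotopy $I'$ is homotopic, relative to $\fix(I')$, to a maximal one $I$ with $\fix(I')\subset\fix(I)$ \cite{BCL20}. By Le Calvez's theorem \cite{LC05}, $\A\sm\fix(I)$ then carries an oriented topological foliation such that every trajectory is homotopic, with fixed endpoints, to a positively transverse path. Below, ``transverse'' means positively transverse.

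Let $\til S$ be the universal cover of a component $S$ of $\A\sm\fix(I)$. The isotopy determines a lift $\til f$ of $f|_S$, which has no fixed point and commutes with the deck transformations. Each leaf $\psi$ in $\til S$ is a properly embedded line bounding two open half-planes $R(\psi)$ and $L(\psi)$. Transverse paths cross $\psi$ at most once, from $R(\psi)$ to $L(\psi)$, and
$$\til f(\ol{L(\psi)})\subset L(\psi),\qquad \til f^{-1}(\ol{R(\psi)})\subset R(\psi).$$
The endpoints of a transverse path can be moved along their leaves, or slightly in any direction, keeping the path transverse. See \cite{LT18} for more background.

\section{The two sides of a circloid}\label{sec:sides}

Let $U$ be $U_+$ or $U_-$. We say that $K$ \emph{attracts from} $U$ if there is a closed subset of $\A$, contained in $U$, whose forward orbit accumulates on every point of $\bd K$. We say that $K$ \emph{repels to} $U$ if the same holds for $f^{-1}$.

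These properties are unchanged when $f$ is replaced by $f^q$, $q\geq1$, because the $f$-orbit of $C$ is the $f^q$-orbit of $C\cup\dots\cup f^{q-1}(C)$. They are also unchanged when $f$ is replaced by a map $f'$ that agrees with it near $K$. Indeed, a set containing $f(z)$ and $f'(z)$ for every $z\in U$ with $f(z)\neq f'(z)$ has the same forward orbit under both maps.

\begin{theorem}\label{th:sides}
Either $K$ attracts from both $U_+$ and $U_-$, or it repels to both.
\end{theorem}

\subsection{Choice of the foliation}
Replacing $f$ by a power, we may assume that $\rho(F,K)$ contains three consecutive integers $d_1,d_2,d_3$ different from $\rho_\pm(F)$. By Theorem \ref{th:KP} they are the rotation numbers of fixed points $x_1,x_2,x_3\in\bd K$.

Identify $\A$ with $\C\sm\{0\}$, and let $(f_t)$ be an identity isotopy whose lift ends at $F$. Let $\ell_{ij}=\ell_{ji}$ be the winding number of $t\mapsto f_t(x_i)-f_t(x_j)$ about $0$. The isotopy $z\mapsto x_jf_t(z)/f_t(x_j)$ fixes $x_j$. Under it, the loop of $x_i$ winds $d_i-d_j$ times about $0$ and $\ell_{ij}-d_j$ times about $x_j$. The ratios $t_{ij}=(\ell_{ij}-d_j)/(d_i-d_j)$ satisfy $t_{ij}+t_{ji}=1$. If for every $j$ the two ratios $t_{ij}$, $i\neq j$, were equal, they would all be $1/2$. But $t_{12}$ is an integer.

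We can therefore rename the three points $z_0,x,y$ and choose an isotopy fixing $z_0$ so that:
\begin{itemize}
\item the loops of $x$ and $y$ are linearly independent in $H_1(\A\sm\{z_0\})$;
\item both loops are nontrivial in $H_1(\A)$.
\end{itemize}
Until the end of the proof of Theorem \ref{th:sides}, $F$ is the lift that fixes the lifts of $z_0$, so $\rho_\pm(F)\neq0$. By Proposition \ref{pro:extension} we may assume that $F$ has no fixed point outside $\cK$ and that all orbits of $f$ are relatively compact. This modification does not change the two loops.

Pass to a maximal isotopy $I$ fixing $z_0$, and choose a transverse foliation. The set $Z=\fix(I)$ is contained in $K$ and contains neither $x$ nor $y$. Since $x,y\in\bd U_+\cap\bd U_-$, one component $S$ of $\A\sm Z$ contains $x$, $y$, $U_+$ and $U_-$. It is a hyperbolic Riemann surface with cusps at $\pm\infty$, and we identify $\til S$ with the Poincar\'e disk.

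A \emph{lift} of $U_\pm$ is a component $W$ of its preimage in $\til S$. It contains a horoball based at a parabolic point $\xi(W)$. The trajectories of points near an end stay near that end, so $\til f(W)=W$.

Fix a lift $\til x$ of $x$, and let $\tau$ be the deck transformation with $\til f(\til x)=\tau\til x$. The $\tau$-translates of a transverse path from $\til x$ to $\tau\til x$ form a $\tau$-invariant transverse line $\gamma_x$.

\subsection{Two lemmas on half-planes}

\begin{lemma}\label{lem:confined}
Suppose that $K$ does not attract from $U\in\{U_+,U_-\}$. Let $W$ be a lift of $U$ and let $p\in W$. Then the forward orbit of $p$ stays in the union of the translates of a compact set under the stabilizer of $\xi(W)$. Moreover, every half-plane $L(\psi)$ containing $p$ contains a path converging to $\xi(W)$.
\end{lemma}

\begin{proof}
Say $U=U_-$. Let $C\subset U_-$ be the closed lower side of an essential simple closed curve, chosen to contain the projection of $p$. The set $O=\bigcup_{n\geq0}f^n(C)$ is path-connected and forward invariant. By hypothesis, some disk $D$ at a point of $\bd K$ misses $\ol O$. Thus $O\subset V_-(D)$.

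We claim that no point of $\pi^{-1}(\ol O)$ has a bounded forward $F$-orbit. Otherwise $\pi^{-1}(O)$ contains arbitrarily long orbit segments in a fixed bounded set. By Lemma \ref{lem:discrepancy}, they lie in a fixed compact subset of the closed half-plane of prime ends. So the extension of $F$ has a nonempty compact invariant set there. This set misses the boundary line because $\rho_-(F)\neq0$. Brouwer theory then gives a fixed point in $\cU_-$, a contradiction.

Let $\Omega$ be the component of $\A\sm\ol O$ containing $U_+$. It contains $D$, and its closure contains $\bd K$. We show that $Z\subset\Omega$. By the claim, $Z$ misses $\ol O$. Suppose that $z\in Z$ lies in another component $Q$ of $\A\sm\ol O$. Then $Q$ meets $K$ and misses $\bd K$, while $\bd Q\subset\ol O$. So $Q$ is a component of $\inter K$, and it is invariant. It misses a vertical line through $D$. Hence the component of $\pi^{-1}(Q)$ containing a lift of $z$ is bounded and $F$-invariant, and its boundary contradicts the claim.

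Since $\Omega\cup\{+\infty\}$ is an open disk, some essential simple closed curve in $\Omega$ separates $Z$ from $\ol O$. Its closed lower side $\Delta$ is a punctured disk in $S$ containing $O$. The preimage of $O$ in $W$ is connected, so it lies in the component of the preimage of $\Delta$ attached to $\xi(W)$. The projection of the forward orbit of $p$ lies in a compact subset of $\Delta$. This gives the first assertion.

The orbit of $p$ leaves every compact subset of $\til S$, so it converges to $\xi(W)$. Its projection is relatively compact in $S$, so consecutive points of the orbit can be joined by transverse paths of uniformly bounded hyperbolic diameter. Their concatenation converges to $\xi(W)$ and cannot leave $L(\psi)$.
\end{proof}

\begin{lemma}\label{lem:free}
There is $n\geq1$ with the following property. For every lift $\til y$ of $y$, a transverse path from $\til y$ to $\til f^n(\til y)$ meets a leaf $\psi$ such that $L(\psi)$ or $R(\psi)$ is disjoint from its image under $\tau$.
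\end{lemma}

\begin{proof}
We first bound the number of times a transverse loop $\Gamma\subset S$ meets a leaf. Work in the sphere, where the singular set is $Z\cup\{\pm\infty\}$. The loop meets no closed leaf, since it could cross it in only one direction. Consider the winding function of $\Gamma$, defined on its complement up to a constant. It is monotone along each leaf, and changes by one for every parameter at which $\Gamma$ crosses the leaf.

By the Poincar\'e--Bendixson theorem, the limit set of a half-leaf contains a singular point or is a closed leaf. In the second case the closed leaf bounds a disk that misses $\Gamma$ and contains a singular point. In both cases the winding function is eventually equal, along the half-leaf, to its value at a singular point. So the number of parameters at which $\Gamma$ meets a given leaf is at most the oscillation of the winding function on the singular set. This oscillation depends only on the free homotopy class of $\Gamma$ in $S$, up to inversion. Let $n$ be its value for the class of $\tau$.

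Suppose that the conclusion fails for some $\til y$, and let $\nu$ be the deck transformation with $\til f(\til y)=\nu\til y$. Let $\psi$ be a leaf met by the path. Its projection meets the transverse loop of $y$, so it is not closed, and no nontrivial deck transformation preserves $\psi$. By assumption, the half-planes $L(\psi)$ and $L(\tau\psi)$ are then strictly nested.

We claim that $\psi$ meets a $\tau$-invariant transverse line. If two of the leaves $\tau^k\psi$ meet a common flow box, a transversal of the box crosses two consecutive ones. So $\psi$ and $\tau\psi$ are joined by a transverse path, from which we obtain such a line. Otherwise the leaves $\tau^k\psi$ form a locally finite nested family. Then $\bigcap_kL(\tau^k\psi)$ and $\bigcap_kR(\tau^k\psi)$ are open and closed, hence empty. It follows that $\gamma_x$ meets both sides of $\psi$, so it meets $\psi$.

Two $\tau$-invariant transverse lines that meet a common leaf $\psi$ meet the same leaves: the translates of $\psi$ and of the leaves separating $\psi$ from $\tau\psi$. The union of the leaves meeting such a line is open. By connectedness, all leaves met by our path meet a single $\tau$-invariant transverse line $\gamma$.

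Let $\psi_0$ be the leaf through $\til y$. The $n+1$ leaves $\nu^i\psi_0$, $0\leq i\leq n$, meet $\gamma$ and have the same projection. By the choice of $n$, two of them meet $\gamma$ at points that differ by a power of $\tau$. So $\nu^j\psi_0=\tau^m\nu^i\psi_0$ with $i\neq j$, and therefore $\nu^{j-i}=\tau^m$. This contradicts the independence of the loops of $x$ and $y$ in homology.
\end{proof}

\subsection{Proof of Theorem \ref{th:sides}}
Let $n$ be given by Lemma \ref{lem:free}. Choose a disk $B\subset S$ at $y$ so small that, for each lift $\til B$ with corresponding point $\til y$, the set $\til f^{-1}(\til B)$ lies on the right of the leaf through $\til y$, and $\til f^{n+1}(\til B)$ lies on the left of the leaf through $\til f^n(\til y)$.

Let $\beta$ be a path from $-\infty$ to $+\infty$ formed by a ray in $U_-$, a path in $B$ and a ray in $U_+$. It has nonzero algebraic intersection with the loop of $x$. This number is the sum of the intersection numbers of the lifts of $\beta$ to the annulus $\hat S=\til S/\langle\tau\rangle$ with the core of $\hat S$. So one of these lifts joins the two ends of $\hat S$. Lift it further to a path $\til\beta$ in $\til S$. This path consists of a ray in a lift $W_-$ of $U_-$, a path in a lift $\til B$ of $B$, and a ray in a lift $W_+$ of $U_+$.

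Apply Lemma \ref{lem:free} to the lift of $y$ in $\til B$, obtaining a leaf $\psi$. The sets $W_\pm$ are invariant and meet $\til B$, so each of them meets both $L(\psi)$ and $R(\psi)$. Reversing time if necessary, we may assume that $L=L(\psi)$ is disjoint from $\tau L$. We show that $K$ then attracts from both sides.

By Brouwer theory the half-planes $\tau^kL$ are pairwise disjoint, and so are their closures. A flow box meets at most one of these closures, since a half-plane $\ol{L(\psi')}$ that meets the box contains all its plaques beyond a certain one. Hence $\ol L$ projects properly to $\hat S$. As $\ol L$ has one end, its projection tends to a single end $e$ of $\hat S$.

Suppose that $K$ does not attract from $U_-$. The argument for $U_+$ is the same.

\begin{claim*}
If a lift $W$ of $U_-$ meets $L$, then paths converging to $\xi(W)$ project to paths tending to $e$, and $\tau^2W$ does not meet $L$.
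\end{claim*}

\begin{proof}
Write $\xi=\xi(W)$. The forward orbit of a point of $W\cap L$ stays in $L$ and tends to infinity, so its projection tends to $e$. If $\tau$ fixed $\xi$, it would generate a subgroup of finite index in the cyclic stabilizer of $\xi$. By Lemma \ref{lem:confined} the projection of the orbit would then be relatively compact. So $\tau\xi\neq\xi$. Consequently everything that converges to $\xi$ tends to one and the same end of $\hat S$, and this end is $e$.

If $\tau^2W$ also met $L$, Lemma \ref{lem:confined} would give a path in $L$ from $\xi$ to $\tau^2\xi$. Its image in $\tau L$ goes from $\tau\xi$ to $\tau^3\xi$. These pairs of points are linked on the circle at infinity, contradicting $L\cap\tau L=\emptyset$.
\end{proof}

By the claim, the tail of $\til\beta$ in $W_-$ tends to $e$ in $\hat S$. So its tail in $W_+$ tends to the other end. Join the latter tail to $L$ within $W_+$, and continue with a proper ray in $L$. We obtain a proper path $\omega\subset W_+\cup L$ whose projection joins the two ends of $\hat S$. It meets $\gamma_x$ in a compact set, with intersection number $\pm1$, so it separates the two tails of $\gamma_x$.

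Choose $m$ so that both $\omega$ and $\tau^2\omega$ separate $\til f^{-m}(\til x)$ from $\til f^m(\til x)$. Since $x\in\bd U_-$, some lift $W$ of $U_-$ contains a point so close to $\til x$ that its iterates of orders $-m$ and $m$ are separated in the same way. Being connected and invariant, $W$ meets $\omega$ and $\tau^2\omega$. It misses all lifts of $U_+$, so it meets $L$ and $\tau^2L$. Thus $\tau^{-2}W$ and $W$ both meet $L$, contrary to the claim. \qed

\subsection{Small disks at periodic points}
We return to the original map $f$. Let $x\in\bd K$ be periodic, with rotation number $r\notin\{\rho_+(F),\rho_-(F)\}$. Call $q$ \emph{admissible} for $x$ if $f^q(x)=x$ and $q|\rho_\pm(F)-r|>2$ for both signs.

\begin{lemma}\label{lem:inout}
Let $q$ be admissible for $x$, let $g=f^q$, and let $D$ be a disk at $x$ such that $D\cup g(D)$ lies in an open disk. Let $V=V_+(D)$ or $V_-(D)$. Then either $V\cap g(D)=\emptyset$, in which case $V\subset g(V)$, or $g(V)\cap D=\emptyset$, in which case $g(V)\subset V$.
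\end{lemma}

\begin{proof}
Say $V=V_+(D)$. The inclusions follow from $g(V)=V_+(g(D))$. Let $G$ be the lift of $g$ fixing the lifts of $x$, so that $|\rho_+(G)|>2$. Fix a lift $\til D$ of $D$ and put $\til B=\til D\cup G(\til D)$.

Suppose that both intersections are nonempty. Take a path in $V$ from near the end to $g(D)$, and stop it at its first point in $g(D)$. Continue inside $g(D)$ towards $x$ until $K$ is reached. A lift $r'$ of this path is an access both to $\til B$ and to $G(\til D)$. Symmetrically, there is a path $r''$ that is an access both to $\til B$ and to $\til D$. Then $G\circ r''$ is an access to $G(\til D)$. Lemma \ref{lem:access} gives
$$|u_+(G\circ r'')-u_+(r'')|\leq|u_+(G\circ r'')-u_+(r')|+|u_+(r')-u_+(r'')|\leq2.$$
So $G$ moves a point of the line of prime ends by at most $2$, contradicting $|\rho_+(G)|>2$.
\end{proof}

We say that $f$ is of \emph{attracting type} if $K$ attracts from both sides.

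\begin{corollary}\label{cor:type}
Exactly one of $f$ and $f^{-1}$ is of attracting type. If $f$ is, and $q$ is admissible for $x$, then every sufficiently small disk $D$ at $x$ satisfies
\begin{equation}\label{eq:in}
V_\pm(D)\cap f^q(D)=\emptyset\quad\text{and}\quad V_\pm(D)\subset f^q(V_\pm(D)).
\end{equation}
\end{corollary}

\begin{proof}
Suppose that $f$ is of attracting type. If arbitrarily small disks satisfied $f^q(V_+(D))\subset V_+(D)$, the forward $f^q$-orbit of any closed subset of $U_+$ would avoid a neighborhood of $x$. This is excluded, and likewise for $U_-$. So Lemma \ref{lem:inout} gives \eqref{eq:in}. In turn, \eqref{eq:in} shows that backward orbits of closed subsets of $U_\pm$ avoid a neighborhood of $x$. Such points $x$ exist by Theorem \ref{th:KP}, so $f^{-1}$ is not of attracting type. Theorem \ref{th:sides} completes the proof.
\end{proof}

\section{Stretching of continua}\label{sec:stretch}

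For the rest of the paper we assume that $f$ is of attracting type.

\begin{lemma}\label{lem:stretch}
Let $a<b$ be interior points of $\rho(F,K)$. There are a periodic point $x_0\in\bd K$, an admissible $q$, a disk $D_0$ at $x_0$ satisfying \eqref{eq:in}, a set $P\subset V_+(D_0)\cup V_-(D_0)$ whose closure misses $K$, and an integer $c$, with the following property. If $C\subset\R^2$ is a continuum such that $[0,4c]\subset\pr_1(C)$ and the forward $f^q$-orbit of $\pi(C)$ avoids $P$, then
$$2c+[nqa,nqb]\subset\pr_1(F^{qn}(C))\qquad\text{for all }n\geq0.$$
\end{lemma}

\begin{proof}
By Theorem \ref{th:KP} there are periodic points $x_0,x_1\in\bd K$ with rotation numbers $r_0<a$ and $r_1>b$, both different from $\rho_\pm(F)$. Choose $q$ admissible for both, and so large that the integers $p_i=qr_i$ satisfy $p_0+1<qa$ and $p_1-1>qb$. In particular $p_1-p_0\geq2$.

For $i=0,1$ we choose a disk $D_i$ at $x_i$ satisfying \eqref{eq:in}, with $D_i\cup f^q(D_i)$ contained in an open disk, and a vertical line $Y_i$ through $D_i$. We choose $D_1$ and $Y_1$ first, and then $D_0$ so small that it misses the closure of $Y_1\sm D_1$. Then $P=(Y_0\sm D_0)\cup(Y_1\sm D_1)$ lies in $V_+(D_0)\cup V_-(D_0)$.

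Take lifts $\til D_i$ and $\til Y_i$ through a lift $\til x_i$ of $x_i$, and put $D_i'=T^{-p_i}F^q(\til D_i)$. For $j\neq0$, the set $D_i'$ misses $T^j\til D_i$. By \eqref{eq:in} it also misses the rest of $T^j\til Y_i$. Since it contains $\til x_i$, it lies strictly between $T^{-1}\til Y_i$ and $T\til Y_i$. Let $c$ be an integer such that $|\pr_1|<c$ on the sets $\til D_i$, $D_i'$ and $\til Y_i$.

Suppose that a continuum $C'$ meets $T^j\til D_0$ and $T^k\til D_1$, where $k-j\geq2c$. Then $F^q(C')$ contains a point $v_0\in T^{j+p_0}D_0'$, which is on the left of $T^{j+p_0+1}\til Y_0$. It also contains a point $v_1\in T^{k+p_1}D_1'$, which is on the right of $T^{k+p_1-1}\til Y_1$. Since $k+p_1-c\geq j+p_0+c+2$, the point $v_1$ is on the right of the first line and $v_0$ is on the left of the second. So $F^q(C')$ meets both lines. If its projection avoids $P$, it therefore meets $T^{j+p_0+1}\til D_0$ and $T^{k+p_1-1}\til D_1$. The new exponents again differ by at least $2c$.

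A continuum $C$ as in the statement meets $T^c\til Y_0$ and $T^{3c}\til Y_1$, hence $T^c\til D_0$ and $T^{3c}\til D_1$. By induction, $F^{qn}(C)$ meets $T^{c+n(p_0+1)}\til D_0$ and $T^{3c+n(p_1-1)}\til D_1$. The conclusion follows.
\end{proof}

Let $E\subset\A$ be compact, with $f(E)\subset E$, and let $a<b$. We say that $F$ \emph{stretches $E$ at rates $[a,b]$} if there are integers $M$ and $n_0$ such that every continuum $C\subset\pi^{-1}(E)$ satisfies
\begin{equation}\label{eq:stretch}
[0,M]\subset\pr_1(C)\ \Longrightarrow\ [na,nb]\subset\pr_1(F^n(C))\quad\text{for all }n\geq n_0.
\end{equation}
By $T$-equivariance, $\wid(C)\geq M+1$ then implies $\wid(F^n(C))\geq n(b-a)$ for $n\geq n_0$.

The displacement of $F$ is bounded on compact sets. So applying Lemma \ref{lem:stretch} to a slightly larger interval gives the following.

\begin{corollary}\label{cor:stretch}
For interior points $a<b$ of $\rho(F,K)$ there is a neighborhood of $K$ in which $F$ stretches every compact forward invariant set at rates $[a,b]$.
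\end{corollary}

\begin{proof}[Proof of Theorem \ref{th:dichotomy}]
Fix one interval $[a,b]$, and let $M$ be the corresponding constant for $E=K$. We show that $M+1$ has the required properties.

If $\wid(C)\geq M+1$, the widths of the iterates of $C$ tend to infinity. Given any other interval $[a',b']$ in the interior of $\rho(F,K)$, some iterate of $C$ therefore satisfies the hypothesis of \eqref{eq:stretch} for that interval, up to translation. So every point of $[a',b']$ is a limit of points of the sets $\frac1n\pr_1(F^n(C))$. These intervals accumulate only on $\rho(F,K)$, which proves (1).

If $n\geq n_0$ and $\wid(F^{-n}(C))\geq M+1$, then $\wid(C)\geq n(b-a)$. This proves (2). Finally, $\cK$ contains arbitrarily wide continua, so (2) for $f$ is incompatible with (1) for $f^{-1}$.
\end{proof}

\begin{lemma}\label{lem:itinerary}
Assume \eqref{eq:stretch} and let $n\geq n_0$. Let $(k_i)_{i\geq0}$ be integers with $k_0=0$ and $k_{i+1}-k_i\in[na,nb-M]$. Then every continuum $C\subset\pi^{-1}(E)$ with $[0,M]\subset\pr_1(C)$ contains a point $z$ such that $\pr_1(F^{ni}(z))\in k_i+[0,M]$ for all $i\geq0$.
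\end{lemma}

\begin{proof}
Inductively choose continua $C_0\subset C$ and $C_{i+1}\subset F^n(C_i)$ with $\pr_1(C_i)=k_i+[0,M]$. Take $z\in\bigcap_iF^{-ni}(C_i)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
Given an interior point $\alpha$, take $a<\alpha<b$ in the interior of $\rho(F,K)$ and apply Corollary \ref{cor:stretch} to $E=\bd K$. Put $d=2M+1$, and choose $n\geq n_0$ with $[n\alpha-2d,n\alpha+2d]\subset[na,nb-M]$. For each $i\geq1$ there are two choices of $k_i\in d\Z\cap[in\alpha,in\alpha+2d)$. Every resulting sequence is realized as in Lemma \ref{lem:itinerary}. The points obtained project into the set $\Lambda\subset\bd K$ of points whose lifts $z$ satisfy
$$|\pr_1(F^{nj}(z)-F^{ni}(z))-(j-i)n\alpha|\leq2d+M\qquad\text{for all }0\leq i\leq j.$$
This set is compact and forward invariant under $f^n$.

If two sequences first differ at the index $i+1$, the displacements under $F^n$ of the corresponding points at time $ni$ differ by at least $d-2M=1$. The displacement is uniformly continuous on $K$, so $f^n|_\Lambda$ has entropy at least $\log2$. The variational principle gives an ergodic measure for $f^n|_\Lambda$ with positive entropy. Its average over $n$ iterates of $f$ has the required properties.
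\end{proof}

\section{The one-dimensional model}\label{sec:model}

This section proves Theorem \ref{th:model}. We collapse twice: first inside $K$, and then inside a locally connected forward invariant continuum that contains $K$.

\subsection{Collapsing stable continua}
Call a continuum in $\R^2$ \emph{stable} if the widths of its forward iterates under $F$ are bounded.

\begin{lemma}\label{lem:collapse}
Let $E$ be an essential annular continuum with $f(E)\subset E$, and suppose that $F$ stretches $E$ at some rates. There is a proper continuous surjection $h\colon\A\to\A$, homotopic to the identity, whose fibers are the points of $\A\sm E$ and the projections of the maximal stable continua of $\pi^{-1}(E)$. The set $h(E)$ is an essential annular continuum with empty interior.
\end{lemma}

\begin{proof}
All forward iterates of a stable continuum in $\pi^{-1}(E)$ have width less than $M+1$. The union of two intersecting stable continua is stable. So every point of $\pi^{-1}(E)$ lies in a unique maximal one. Hausdorff limits of stable continua are stable, so this decomposition is upper semicontinuous.

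A maximal stable continuum is disjoint from its nontrivial translates, since otherwise it would equal one of them. It does not separate the plane, since adding its bounded complementary components keeps it stable and inside $\pi^{-1}(E)$. Moore's theorem (see \cite[Section 25]{Dav86}) now provides $h$. Clearly $h(E)$ is an essential annular continuum. Let $\til h$ be a lift of $h$. Preimages of continua under $\til h$ are continua, because its fibers are connected.

Suppose that $\til h(\pi^{-1}(E))$ contains a closed disk $\Delta$. The continuum $\til h^{-1}(\Delta)$ is not stable. After a translation, it therefore contains points $v,w$ with
$$\pr_1F^m(v)<-M-1\quad\text{and}\quad\pr_1F^m(w)>2M+1$$
for some $m\geq0$. Fix $n$ and a sequence $(k_i)$ as in Lemma \ref{lem:itinerary}. Let $Q$ be the compact set of points $z\in\pi^{-1}(E)$ with $\pr_1F^{m+ni}(z)\in k_i+[0,M]$ for all $i\geq0$.

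The set $\til h(Q)$ contains neither $\til h(v)$ nor $\til h(w)$. By Lemma \ref{lem:itinerary}, it meets every arc joining these points in $\Delta$. So it separates $\Delta$, and hence contains a nondegenerate continuum $J$. Every point of $\til h^{-1}(J)$ stays, under forward iteration, within horizontal distance $M+1$ of a point of $Q$. Thus $\til h^{-1}(J)$ is stable, and is a single fiber. This contradicts the choice of $J$.
\end{proof}

Apply the lemma to $E=K$. By Theorem \ref{th:dichotomy}(2), the stable continua in $\cK$ are exactly those whose full orbit has bounded width. The decomposition is therefore invariant under both $f$ and $f^{-1}$, and $f$ induces a homeomorphism $f'$ of $\A$ isotopic to the identity.

The set $K'=h(K)$ has empty interior, so each of its points lies in $h(\ol{U_+})\cup h(\ol{U_-})$. Hence $K'=h(\bd K)$, and $K'$ is the boundary of both of its complementary components. So $K'$ is a cofrontier. The lift $\til h$ changes the first coordinate by a bounded amount on $\cK$. Consequently $K'$ has the same rotation interval as $K$, and $f'$ is of attracting type by Theorem \ref{th:dichotomy}. All stable continua in the lift of $K'$ are points.

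The fibers of $h|_K$ are as described in Theorem \ref{th:model}(1). They are non-separating continua, so by the Cartwright--Littlewood theorem \cite{CL51} a periodic fiber contains a periodic point of the same period. It remains to show that $f'|_{K'}$ is conjugate to a natural extension with the stated properties. We drop the primes and assume for the rest of this section that
\begin{equation}\label{eq:reduced}
K\text{ is a cofrontier, and every stable continuum in }\cK\text{ is a point.}
\end{equation}

\subsection{A locally connected trapping continuum}

\begin{lemma}\label{lem:trap}
There is a compact set $E_0$ whose interior meets $K$, such that $f(E_0)\subset E_0$ and $\bigcap_{n\geq0}f^n(E_0)=K$.
\end{lemma}

\begin{proof}
Take $x_0$, $q$, $D_0$ and $P$ from Lemma \ref{lem:stretch}, for some $a<b$, and put $g=f^q$. For a disk $D$ at $x_0$ let $E(D)=\A\sm(V_+(D)\cup V_-(D))$. This is a compact set containing $K\cup D$, and $g(E(D))\subset E(D)$ when \eqref{eq:in} holds. The set $E(D_0)$ avoids $P$. So a continuum in its lift with width at least $4c+1$ has an $n$-th iterate under $F^q$ with width at least $nq(b-a)$.

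Let $\gamma$ be a compact path in $U_+$ starting in $V_+(D_0)$. Then $g^{-n}(\gamma)$ also starts in $V_+(D_0)$. For large $n$, every subpath of $g^{-n}(\gamma)$ outside $V_+(D_0)$ has lifts of width less than $4c+1$, because its $n$-th iterate is a subpath of $\gamma$. Together with both parts of Lemma \ref{lem:discrepancy}, this gives a constant $c_1$, independent of $\gamma$, such that
\begin{equation}\label{eq:c1}
|\delta_+|\leq c_1\ \text{ on }g^{-n}(\gamma)\quad\text{for all large }n.
\end{equation}

Let $r_0$ be the rotation number of $x_0$. Fix $l$ with $lq|\rho_+(F)-r_0|>2c_1+2$. As $w\in U_+$ tends to $x_0$, it tends to the circle of prime ends. Under $F^{-ql}$, the coordinate $u_+$ of a lift of $w$ then changes by $-lq\rho_+(F)$, and its first coordinate by $-lqr_0$, with total error less than $2$. Hence there is a neighborhood $N$ of $x_0$ such that
$$|\delta_+(g^{-l}(w))-\delta_+(w)|>2c_1\qquad\text{for all }w\in N\cap U_+.$$
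By \eqref{eq:c1}, $g^{-n}(\gamma)$ avoids $N$ for all large $n$. Shrinking $N$, we obtain the same statement for $U_-$.

Let $D\subset N\cap D_0$ be a disk at $x_0$ satisfying \eqref{eq:in}. We have shown that $g^{-n}(\gamma)\subset V_+(D)$ for large $n$, and likewise on the lower side. Thus $\bigcup_ng^n(V_\pm(D))=U_\pm$, that is, $\bigcap_ng^n(E(D))=K$. Take $E_0=\bigcup_{j=0}^{q-1}f^j(E(D))$.
\end{proof}

\begin{lemma}\label{lem:peano}
There is a locally connected essential annular continuum $E$ such that $f(E)\subset E$, $\bigcap_{n\geq0}f^n(E)=K$, and $F$ stretches $E$ at some rates.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the closed set of points of $K$ whose forward orbit never meets $\inter E_0$. The forward iterates of a continuum in $\Sigma$ avoid a fixed disk at a point of $K$, hence a vertical line through that disk. So the continuum lifts to a stable one. By \eqref{eq:reduced}, $\Sigma$ is totally disconnected.

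Choose $\epsilon>0$ such that the $\epsilon$-neighborhood of $K$ lies in a closed essential annulus inside the neighborhood given by Corollary \ref{cor:stretch}, for some rates. Given $z\in K\sm\Sigma$ and $\eta>0$, Lemma \ref{lem:trap} and continuity provide a small closed disk at $z$ whose iterates stay $\eta$-close to $K$ and tend to $K$. The set $K\sm\Sigma$ is a countable union of compact sets. We can therefore cover it by the interiors of a sequence of such disks $B_i$, with constants $\eta_i<\epsilon$ tending to $0$. Put
$$E_1=K\cup\bigcup_{i}\bigcup_{n\geq0}f^n(B_i).$$
Only finitely many of the disks $f^n(B_i)$ leave any given neighborhood of $K$. Hence $E_1$ is a continuum, $f(E_1)\subset E_1$, and $f^n(E_1)$ tends to $K$. Moreover, $E_1$ is a neighborhood of $K\sm\Sigma$, and near any point outside $K$ it is a finite union of closed disks.

Let $E$ be the union of $E_1$ with its bounded complementary components. It is an essential annular continuum with $f(E)\subset E$. A closed essential annulus containing $f^n(E_1)$ also contains $f^n(E)$. So $\bigcap_nf^n(E)=K$, and Corollary \ref{cor:stretch} applies to $E$.

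At every point $z\notin\Sigma$ of $E_1$, nearby points of $E_1$ are joined to $z$ by small continua in $E_1$. A nearby point of $E\sm E_1$ is joined to $E_1$, within $E$, by an initial part of the segment towards $z$. Thus $E$ is connected im kleinen at every point outside $\Sigma$. If a continuum is not locally connected, it fails to be connected im kleinen at all points of some nondegenerate subcontinuum \cite[Theorem 5.12]{Nad92}. Since $\Sigma$ is totally disconnected, $E$ is locally connected.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:model}}
Apply Lemma \ref{lem:collapse} to the continuum $E$ of Lemma \ref{lem:peano}, and denote the resulting map by $h$. The continuum $h(E)$ is locally connected and annular, and has empty interior. It contains at most one simple closed curve, since the union of two would have a bounded complementary component, which would lie in $h(E)$. All its subcontinua are therefore locally connected \cite[\S51]{Kur68}. In particular so is $X=h(K)$. Since $X$ separates the ends of $\A$, it contains exactly one simple closed curve.

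The map $f$ sends each fiber of $h|_E$ into a fiber, so it induces a continuous surjection $\varphi\colon X\to X$. Define
$$H\colon K\to\varprojlim(X,\varphi),\qquad H(z)=\bigl(h(f^{-n}(z))\bigr)_{n\geq0}.$$
This map is continuous and semiconjugates $f|_K$ to the natural extension. For a backward orbit $(x_n)$ of $\varphi$, the sets $f^n(h^{-1}(x_n))$ form a decreasing sequence of continua. Their intersection is a continuum in $\bigcap_nf^n(E)=K$, and it equals the preimage of $(x_n)$ under $H$. It lifts to a stable continuum, so it is a point by \eqref{eq:reduced}. Hence $H$ is a conjugacy.

\smallskip\noindent\emph{Mixing.}
Let $\til X=\til h(\cK)$, a locally connected and uniquely arcwise connected space, and let $\Phi$ be the lift of $\varphi$ induced by $F$. If $J\subset\til X$ is an arc, the continuum $C=\til h^{-1}(J)$ is not stable. The sets $F^n(C)$ have widths tending to infinity and lie in shrinking neighborhoods of $\cK$. Lemma \ref{lem:dense} therefore gives the following. For any finitely many nonempty open subsets $O_i$ of $\til X$ and every large $n$, there is $k$ such that $\Phi^n(J)$ meets all the sets $T^kO_i$. Every nondegenerate subcontinuum of $X$ contains an arc, so its images converge to $X$. Every nonempty open subset of $X$ contains an arc as well, so $\varphi$ is mixing.

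\smallskip\noindent\emph{Periodic points.}
Let $J=[v,w]\subset\til X$ be an arc interior to a longer arc, and order it from $v$ to $w$. The longer arc determines a component of $\til X\sm\{v\}$ and a component of $\til X\sm\{w\}$ that miss $J$. They are open, and every connected set meeting both contains $J$. By the previous paragraph, some map $\Psi=T^{-k}\Phi^n$, $n\geq1$, satisfies $\Psi(J)\supset J$.

Choose $s,s'\in J$ with $\Psi(s)=v$ and $\Psi(s')=w$. Replacing $\Psi$ by $\Psi^2$ and choosing again if necessary, we may assume $s<s'$. Let $r\colon\til X\to J$ send a point to the first point of $J$ on an arc from it to $J$. This retraction is locally constant outside $J$. If $s=v$, then $s$ is fixed by $\Psi$. Otherwise let $t$ be the first point of $[s,s']$ with $r(\Psi(t))\geq t$. Then $t>s$ and $r(\Psi(t))=t$. If $\Psi(t)\notin J$, the map $r\circ\Psi$ equals $t$ near $t$, contradicting the choice of $t$. So $\Psi(t)=t$. Thus every arc of $X$ contains a periodic point of $\varphi$.

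\smallskip\noindent\emph{The attractor.}
We use the construction of Barge and Martin \cite{BM90}. Add the two ends to $\A$, obtaining a sphere $\mathbb S^2$. Since $E$ is locally connected, the Riemann maps of its two complementary disks, centered at $\pm\infty$, extend continuously to the boundary. Let $\kappa\colon\mathbb S^2\to\mathbb S^2$ be the identity on $E$, and be given in these coordinates by $se^{i\theta}\mapsto\min(2s,1)e^{i\theta}$. Then $\kappa$, and hence $f\circ\kappa$, is a uniform limit of orientation-preserving homeomorphisms.

By Brown's theorem \cite{Bro60}, $\varprojlim(\mathbb S^2,f\circ\kappa)$ is a sphere. The natural extension preserves its orientation and fixes the two constant sequences $\pm\infty$. The map $f\circ\kappa$ agrees with $f$ on $E$ and sends a neighborhood of $E$ into $E$. So the sequences with all terms in $E$ form an attractor, on which the natural extension is conjugate to $f|_K$.

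A path joining the two fixed points has every coordinate meeting $E$, so by compactness it meets the attractor. The attractor is homeomorphic to $K$. By Alexander duality it has two complementary components, and none of its proper closed subsets separates the sphere. It is therefore a cofrontier in the annulus obtained by removing the two fixed points. This completes the proof of Theorem \ref{th:model}. \qed

\section{Circloids invariant by diffeomorphisms}\label{sec:smooth}

We prove Theorem \ref{th:smooth}. The map $f$ is still of attracting type, and we no longer assume \eqref{eq:reduced}. We show that $\bd K$ is the closure of an unstable branch.

Choose an irrational $\alpha\neq\rho_\pm(F)$ in the interior of $\rho(F,K)$. Let $\mu$ be an ergodic measure on $\bd K$ with positive entropy and rotation number $\alpha$, given by Corollary \ref{cor:entropy}. By Ruelle's inequality, $\mu$ is hyperbolic of saddle type. We use Katok's theorem \cite{Kat80} in the following form (see \cite[Supplement, S.5]{KH95} and \cite[Section 2]{BCS22}). There is a sequence of pairwise homoclinically related hyperbolic horseshoes $\Lambda_j$, contained in shrinking neighborhoods of the support of $\mu$, all of whose invariant probabilities converge to $\mu$ as $j\to\infty$.

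The rotation number of a periodic orbit in $U_\pm$ can be computed with the coordinate $u_\pm$. So it is close to $\rho_\pm(F)$ if the orbit is close to $K$. It follows that for large $j$ all periodic orbits of $\Lambda_j$ lie in $K$. Fix such a $j$. Choose a periodic point $p\in\Lambda_j$ having transverse homoclinic points on all four of its branches; all but finitely many periodic points of a horseshoe have this property.

Since $\alpha$ is irrational, the periodic orbits of the horseshoes realize infinitely many rotation numbers. So $p$ is homoclinically related to an orbit with a different rotation number. By the inclination lemma, each unstable branch of $p$ meets the stable manifold of that orbit, and each stable branch meets its unstable manifold. Consequently, an arc starting at $p$ in an unstable branch has lifts whose forward iterates have unbounded width. The same holds for arcs in stable branches and backward iterates.

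By Theorem \ref{th:dichotomy}(2), $K$ contains no arc of $W^s(p)$ starting at $p$. In particular $p\in\bd K$. Take topological coordinates near $p$ in which an iterate $f^k$ is $(s,t)\mapsto(2s,t/2)$. Let $C\subset\bd K$ be a nondegenerate continuum through $p$ inside the square $[-1,1]^2$. It is not contained in the stable axis. So for large $n$ it has a subcontinuum through $p$ that lies in $\{|s|\leq2^{-n}\}$ and meets $\{|s|=2^{-n}\}$. The image of this subcontinuum under $f^{kn}$ lies in $\bd K\cap\{|t|\leq2^{-n}\}$ and joins $p$ to $\{|s|=1\}$. Passing to a limit, $\bd K$ contains a local unstable branch of $p$, and by invariance the whole branch. This branch contains arcs with arbitrarily wide lifts, so it is dense in $\bd K$ by Lemma \ref{lem:dense}. \qed

\begin{thebibliography}{KLN15}

\bibitem[BG91]{BG91} M.~Barge and R.~M. Gillette, \emph{Rotation and periodicity in plane separating continua}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 619--631.

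\bibitem[BM90]{BM90} M.~Barge and J.~Martin, \emph{The construction of global attractors}, Proc. Amer. Math. Soc. \textbf{110} (1990), 523--525.

\bibitem[BCL20]{BCL20} F.~B\'eguin, S.~Crovisier and F.~Le~Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. \textbf{22} (2020), 1971--2046.

\bibitem[BO15]{BO15} J.~P. Boro\'nski and P.~Oprocha, \emph{Rotational chaos and strange attractors on the 2-torus}, Math. Z. \textbf{279} (2015), 689--702.

\bibitem[BS23]{BS23} J.~P. Boro\'nski and S.~\v Stimac, \emph{Densely branching trees as models for H\'enon-like and Lozi-like attractors}, Adv. Math. \textbf{429} (2023), 109191.

\bibitem[Bro60]{Bro60} M.~Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. \textbf{11} (1960), 478--483.

\bibitem[BCS22]{BCS22} J.~Buzzi, S.~Crovisier and O.~Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. (2) \textbf{195} (2022), 421--508.

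\bibitem[CL51]{CL51} M.~L. Cartwright and J.~E. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. (2) \textbf{54} (1951), 1--37.

\bibitem[CP18]{CP18} S.~Crovisier and E.~Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. \textbf{93} (2018), 377--400.

\bibitem[Dav86]{Dav86} R.~J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[Fra88]{Fra88} J.~Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. (2) \textbf{128} (1988), 139--151.

\bibitem[FL03]{FL03} J.~Franks and P.~Le~Calvez, \emph{Regions of instability for non-twist maps}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 111--141.

\bibitem[GT24]{GT24} A.~Garc\'ia-Sassi and F.~A. Tal, \emph{Fully chaotic conservative models for some torus homeomorphisms}, arXiv:2404.02341.

\bibitem[GT26]{GT26} A.~Garc\'ia-Sassi and F.~A. Tal, \emph{Essential factors for surface homeomorphisms}, arXiv:2610.16743.

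\bibitem[Han90]{Han90} M.~Handel, \emph{The rotation set of a homeomorphism of the annulus is closed}, Comm. Math. Phys. \textbf{127} (1990), 339--349.

\bibitem[JK17]{JK17} T.~J\"ager and A.~Koropecki, \emph{Poincar\'e theory for decomposable cofrontiers}, Ann. Henri Poincar\'e \textbf{18} (2017), 85--112.

\bibitem[Kat93]{Kat93} H.~Kato, \emph{Concerning continuum-wise fully expansive homeomorphisms of continua}, Topology Appl. \textbf{53} (1993), 239--258.

\bibitem[Kat80]{Kat80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

\bibitem[KH95]{KH95} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, with a supplement by A.~Katok and L.~Mendoza, Cambridge University Press, 1995.

\bibitem[Kor17]{Kor17} A.~Koropecki, \emph{Realizing rotation numbers on annular continua}, Math. Z. \textbf{285} (2017), 549--564; arXiv:1507.06440.

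\bibitem[KLN15]{KLN15} A.~Koropecki, P.~Le~Calvez and M.~Nassiri, \emph{Prime ends rotation numbers and periodic points}, Duke Math. J. \textbf{164} (2015), 403--472.

\bibitem[KP19]{KP19} A.~Koropecki and A.~Passeggi, \emph{A Poincar\'e--Bendixson theorem for translation lines and applications to prime ends}, Comment. Math. Helv. \textbf{94} (2019), 141--183; arXiv:1701.04644.

\bibitem[Kur68]{Kur68} K.~Kuratowski, \emph{Topology, Vol. II}, Academic Press, 1968.

\bibitem[LC88]{LC88} P.~Le~Calvez, \emph{Propri\'et\'es des attracteurs de Birkhoff}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 241--310.

\bibitem[LC05]{LC05} P.~Le~Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{102} (2005), 1--98.

\bibitem[LT18]{LT18} P.~Le~Calvez and F.~A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018), 619--729.

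\bibitem[LT22]{LT22} P.~Le~Calvez and F.~A. Tal, \emph{Topological horseshoes for surface homeomorphisms}, Duke Math. J. \textbf{171} (2022), 2519--2626.

\bibitem[Nad92]{Nad92} S.~B. Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, 1992.

\bibitem[PPS18]{PPS18} A.~Passeggi, R.~Potrie and M.~Sambarino, \emph{Rotation intervals and entropy on attracting annular continua}, Geom. Topol. \textbf{22} (2018), 2145--2186.

\bibitem[PT]{PT} A.~Passeggi and F.~A. Tal, \emph{Conditions implying annular chaos}, arXiv:2305.02963.

\bibitem[Wil67]{Wil67} R.~F. Williams, \emph{One-dimensional non-wandering sets}, Topology \textbf{6} (1967), 473--487.

\end{thebibliography}

\end{document}
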